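\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathbf{G}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{(\mathrm{TT})}

\title[Superrigidity without acylindricity or integrability]{Superrigidity of Chevalley groups on hyperbolic spaces, without acylindricity or integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be measure equivalent, with no integrability assumption, to an elementary Chevalley group of rank at least $2$ over a finitely generated commutative ring. We prove that no action of $\Lambda$ on a hyperbolic space has two independent loxodromic elements. Outside type $C_n$, no action has a loxodromic element at all, and $\Lambda$ has property $\TT$. In particular, every quasimorphism on $\SL_n(\ZZ[x_1,\dots,x_k])$, $n\geq3$, is bounded. Neither the exclusion of type $C_n$ nor commutativity can be dropped.
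\end{abstract}

\maketitle

\section{Main result}

Homomorphisms from higher rank lattices to a mapping class group $\mathrm{MCG}(\Sigma_g)$ have finite image, by Farb, Kaimanovich and Masur \cite{KM,FM}. Bridson and Wade \cite{BW} proved the same for $\mathrm{Out}(F_N)$. Mimura \cite{Mim18} extended both theorems to elementary Chevalley groups over finitely generated commutative rings, and to groups measure equivalent to them through an $L_2$-integrable cocycle. He also showed that their images in acylindrically hyperbolic groups are absolutely elliptic. For lattices more is known: by Haettel \cite{Hae}, no action on a hyperbolic space, acylindrical or not, has a loxodromic element. Manning \cite{Man} had earlier treated Chevalley groups over number rings.

We remove both integrability and acylindricity from Mimura's theorem.

\begin{theorem}[Main Theorem]\label{main}
Let $\Phi$ be a reduced irreducible root system of rank at least $2$, and $A$ a finitely generated commutative ring. Let $\Gamma$ be a quotient of a finite index subgroup of $\E(\Phi,A)$, and let $\Lambda$ be any countable group measure equivalent to $\Gamma$.
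\begin{enumerate}[$(i)$]
\item No isometric action of $\Lambda$ on a hyperbolic geodesic space has two independent loxodromic elements.
\item If $\Phi$ is not of type $C_n$, then no such action has a loxodromic element, and $\Lambda$ has property $\TT$.
\item Every homomorphism from $\Lambda$ to an acylindrically hyperbolic group has absolutely elliptic image. Every homomorphism from $\Lambda$ to $\mathrm{MCG}(\Sigma_g)$ or $\mathrm{Out}(F_N)$ has finite image.
\end{enumerate}
\end{theorem}

Item $(iii)$ is \cite[Theorem~1.1]{Mim18} with the integrability hypothesis deleted. In the language of \cite{BFG}, items $(i)$ and $(ii)$ give properties (NGT) and (NL). The main obstacle to $(ii)$ is the possible existence of quasimorphisms, and the next theorem excludes them.

\begin{theorem}\label{qm}
Let $\Phi$ be reduced, irreducible, of rank at least $2$ and not of type $C_n$. For every commutative ring $A$, every quasimorphism on $\E(\Phi,A)$ is bounded.
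\end{theorem}

By Bavard duality \cite{Cal}, stable commutator length vanishes on these groups. Mimura \cite{Mim10} proved this for $\SL_n(A)$ with $A$ euclidean and $n\geq6$. That settled, for $n\geq 6$, a question of Ab\'ert and Monod on $\SL_n(F[x])$ \cite[Problem~Q]{Mon}; Theorem~\ref{qm} covers all $n\geq3$. The case of $\SL_n(\ZZ[x])$ is left open in \cite{Mim18}, and \cite[Question~2.9]{Mim11} asks about linear and symplectic universal lattices. The two families behave differently.

\begin{theorem}\label{sharp}
\begin{enumerate}[$(1)$]
\item Let $n\geq2$, and let $A$ be a finitely generated commutative ring with infinitely many homomorphisms to $\RR$, such as $\ZZ[x]$. Then $\E(C_n,A)$ has an unbounded quasimorphism, and an action on a hyperbolic space with a loxodromic element.
\item The elementary group $\E_3(\mathbb F_2\langle x,y\rangle)$ over the free associative algebra is acylindrically hyperbolic.
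\end{enumerate}
\end{theorem}

We explain the terminology. Rings are unital, and $B_2$ counts as $C_2$. The group $\E(\Phi,A)$ is generated by the root elements $x_\alpha(a)$ in the simply connected Chevalley group \cite{Stb}. For measure equivalence (ME), see \cite{Fur}. Two loxodromic elements are \emph{independent} if they have no common fixed point on the boundary. A subgroup of $G$ is \emph{absolutely elliptic} if it has bounded orbits in every acylindrical action of $G$ on a hyperbolic geodesic space. A \emph{quasi-cocycle} into a unitary representation $\sigma$ is a map $q$ whose \emph{defect} $\sup_{g,h}\|q(gh)-q(g)-\sigma(g)q(h)\|$ is finite. \emph{Property $\TT$} means that all quasi-cocycles are bounded. A \emph{quasimorphism} is a real valued quasi-cocycle for the trivial representation.

\begin{remark}
By Theorem~\ref{sharp}(1), item $(ii)$ holds for all $A$ exactly when $\Phi\neq C_n$. We do not decide $(ii)$ for type $C_n$ over rings with only finitely many homomorphisms to $\RR$. By Theorem~\ref{sharp}(2), item $(i)$ and the first half of $(iii)$ fail for the noncommutative universal lattice $\E_3(\ZZ\langle x,y\rangle)$. Hence this group does not have the property $\TT/\mathrm T$ studied in \cite{Mim18}.
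\end{remark}

\section{Strategy of the proof of Theorem~\ref{main}}

The first part of the proof is algebraic and establishes Theorem~\ref{qm} (Sections~\ref{s:bg} and~\ref{s:key}). We join a given element to the identity by a polynomial path whose principal minors are monic. Over a semilocal ring, such a path is a bounded product of elements of root $\SL_2$'s. On those, a quasimorphism is close to a Mennicke symbol, which vanishes. A patching argument then gives a global bound. This follows the outline of Suslin's proof that $\SL_n=\E_n$ over polynomial rings \cite{Sus}; the new point is to carry it out for quasimorphisms. Bounded reductions to smaller rank over polynomial rings are due to Vaserstein \cite{Vas} and Gvozdevsky \cite{Gvo}.

The second part is measure theoretic (Sections~\ref{s:tight}--\ref{s:hyp}). Boundedness in probability replaces the $L_2$-induction of \cite{Mim18}. From that paper we keep the idea of exploiting the fact that conjugates of root elements are bounded products of root elements. Theorem~\ref{sharp} is proved in Section~\ref{s:final}.

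Write $\G$ for the simply connected Chevalley scheme of type $\Phi$, and $\E(R)=\E(\Phi,R)$. We use the following results.
\begin{enumerate}[(A)]
\item For every commutative ring $R$, the group $\E(R)$ is normal in $\G(R)$ \cite{Tad}.
\item $\G(R)=\E(R)$ for $R=\ZZ[x_1,\dots,x_k]$ \cite[Corollary~1.2]{Sta}.
\item For $A$ finitely generated and commutative, $\E(A)$ has property (T) \cite[Theorem~1.1]{EJK}. Since (T) is an ME invariant \cite{Fur}, so does $\Lambda$.
\item For such $A$, let $\tilde b$ be a map from $\E_2(A)\ltimes A^2$ to a Hilbert space. Suppose that $\sup_{g,h}\|\tilde b(gh)-\tilde b(g)-\pi(g)\tilde b(h)\|<\infty$ for some unitaries $\pi(g)$, which need not form a representation. Then $\tilde b$ is bounded on $A^2$ (\cite[Theorem~3.4]{Sha} and \cite[Proposition~3]{Oza}).
\end{enumerate}

\section{Quasimorphisms and bounded generation}\label{s:bg}

Rings are commutative until Section~\ref{s:final}. Let $Q(H)$ be the space of homogeneous quasimorphisms on a group $H$, and write $D(\cdot)$ for the defect. Elements of $Q(H)$ are class functions and restrict to homomorphisms on nilpotent subgroups. Every quasimorphism $f$ is within $D(f)$ of an element of $Q(H)$ of defect at most $4D(f)$. See \cite[Section~2.2]{Cal}.

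Let $X$ be the set of root elements, $X_\alpha$ the root subgroups, and $\varphi_\alpha\colon\SL_2\to\G$ the root homomorphisms. Let $\G(R,I)$ be the kernel of $\G(R)\to\G(R/I)$. If $\Phi$ is simply laced, all roots count as long.

\begin{lemma}\label{root}
Let $I$ be an ideal of $R$, let $H\leq\G(R)$ contain $x_\alpha(I)$ for all $\alpha$, and let $\phi\in Q(H)$. Then $\phi(x_\beta(ab))=0$ for all $\beta\in\Phi$ and $a,b\in I$.
\end{lemma}

\begin{proof}
Write $\beta=\gamma+\delta$ with $\gamma,\delta\in\Phi$. The commutator formula for $[x_\gamma(na),x_\delta(nb)]$ holds in a nilpotent subgroup of $H$. Therefore $\sum_{i,j\geq1}n^{i+j}C_{ij}\,\phi(x_{i\gamma+j\delta}(a^ib^j))=0$ for all $n\in\ZZ$, where the $C_{ij}$ are integers and $C_{11}\neq0$. Take the coefficient of $n^2$.
\end{proof}

The next lemma is known; see \cite{Stp} and \cite[Section~4]{Mim18}.

\begin{lemma}\label{univ}
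There is $L=L(\Phi)$ such that the following hold for every ring $R$ and every root element $x$.
\begin{enumerate}[$(1)$]
\item If $g\in\G(R)$, then $gxg^{-1}\in X^L$.
\item If $g\in\G(R,I)$, then $[x,g]$ is a product of $L$ elements $e\,x_\beta(c)e^{-1}$ with $e\in\E(R)$ and $c\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
By specialization, it suffices to treat $R=\ZZ[\G][y]=\ZZ[y]\oplus I$, with $I$ generated by the augmentation ideal, $g$ the generic element and $x=x_\alpha(y)$. Then (1) follows from (A). Also by (A), $[x,g]=\prod_{j=1}^Lx_{\beta_j}(p_j+c_j)$ with $p_j\in\ZZ[y]$ and $c_j\in I$. Put $e_j=\prod_{i\leq j}x_{\beta_i}(p_i)$. Reduction modulo $I$ gives $e_L=1$, so $[x,g]=\prod_je_jx_{\beta_j}(c_j)e_j^{-1}$.
\end{proof}

\begin{lemma}\label{germ}
Let $R$ be a domain, $0\neq s\in R$, and $m\geq1$. There is $N$ with the following property. If $\gamma$ is a product of $m$ root elements with parameters in $s^{-1}R$, and $b\in\G(R,s^NR)$, then $\gamma b\gamma^{-1}\in\G(R)$ and $\phi(\gamma b\gamma^{-1})=\phi(b)$ for all $\phi\in Q(\G(R))$.
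\end{lemma}

\begin{proof}
Fix a closed embedding $\G\subseteq\SL_n$. Choose $l$ such that all $x_\beta(c)$ with $c\in s^{-1}R$, and all $\beta^\vee(s)^{\pm1}$, have entries in $s^{-l}R$. Conjugation by one of these maps $\G(R,s^{j+2l}R)$ into $\G(R,s^jR)$. So we may assume $\gamma=x_\beta(c)$, and we take $N=6l$.

Put $\tau=\beta^\vee(s)$. Then $\tau\gamma\tau^{-1}=x_\beta(s^2c)\in\E(R)$ and $\tau b\tau^{-1}\in\G(R,s^{4l}R)$. By Lemma~\ref{univ}(2),
\[
[\gamma,b]=\prod_{j=1}^L\tau^{-1}e_j\,x_{\beta_j}(c_j)\,e_j^{-1}\tau,\qquad e_j\in\E(R),\quad c_j\in s^{4l}R.
\]
The function $h\mapsto\phi(\tau^{-1}e_jhe_j^{-1}\tau)$ belongs to $Q(\G(R,s^{2l}R))$. By Lemma~\ref{root}, it vanishes at $x_{\beta_j}(c_j)$. Hence $|\phi(\gamma b\gamma^{-1})-\phi(b)|\leq LD(\phi)$. Replace $b$ by $b^k$ and let $k\to\infty$.
\end{proof}

The following is an approximate form of Suslin's lemma on Mennicke symbols with a monic entry \cite{Sus}.

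\begin{lemma}\label{mennicke}
Let $R$ be semilocal with finite residue fields, $B=R[t]$, and $\psi\in Q(\SL_3(B))$. If the upper left entry of $h\in\SL_2(B)$ is monic, then $|\psi(h\oplus1)|\leq CD(\psi)$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to an absolute multiple of $D(\psi)$. The function $\psi$ vanishes on elementary matrices and on elements of finite order. For a unimodular pair $(a,b)$, choose $h\in\SL_2(B)$ with first row $(a,b)$ and put $f(a,b)=\psi(h\oplus1)$. Two choices of $h$ differ by an elementary matrix. Thus $f(a,b+pa)\approx f(a,b)\approx f(b,-a)$ and $f(b,-1)\approx0$.

If $ad-bc=ad'-b'c'=1$, then
\[
\begin{pmatrix}a&b&0\\c&d&0\\0&0&1\end{pmatrix}
\begin{pmatrix}1&0&0\\0&b'&-a\\0&d'&-c'\end{pmatrix}
=\begin{pmatrix}a&bb'&-ab\\c&db'&-ad\\0&d'&-c'\end{pmatrix}.
\]
On the right, add $b$ times the first column to the third, which becomes ${}^t(0,-1,-c')$. Three more elementary operations and a signed permutation of rows give $h''\oplus1$, where $h''$ has first row $(a,bb')$. Hence
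\[
f(a,bb')\approx f(a,b)+f(b',-a)\approx f(a,b)+f(a,b').
\]
It follows that $f(a,b)\approx f(b,a)$, so $f$ is approximately additive in $a$ as well.

Put $\chi(a,b)=\lim_nf(a,b^n)/n$. Then $\chi\approx f$, and $\chi(a,b)$ depends only on $a$ and $b\bmod a$. Moreover, $\chi$ turns products into sums exactly, in each variable. The function $\chi(a,b)-\chi(b,a)$ is bounded and additive, hence zero.

We show that $\chi(a,b)=0$ for $a$ monic, by induction on $\deg a$. First, $\chi(1,b)=\chi(1,1)=0$. Let $\deg a\geq1$, and let $J$ be the Jacobson radical of $R$. The ring $B/(a,J)$ is finite, so $b^n=1$ in it for some $n\geq1$. The remainder $b_1$ of $b^n$ on division by $a$ is then congruent to $1$ modulo $JB$. So $u=b_1(0)$ is a unit, and $a-a(0)u^{-1}b_1=ta_1$ with $a_1$ monic of smaller degree. Therefore
\[
n\chi(a,b)=\chi(ta_1,b_1)=\chi(t,u)+\chi(a_1,b_1)=\chi(1,u)+0=0.\qedhere
\]
\end{proof}

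We now introduce principal minors. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\omega_i$ the fundamental weights, and $\varphi_i=\varphi_{\alpha_i}$. In the Weyl module of highest weight $\omega_i$, let $v_i$ and $v_i'$ be the standard basis vectors of weights $\omega_i$ and $\omega_i-\alpha_i$. Let $\Delta_i(g)$ and $\Delta_i'(g)$ be their coefficients in $gv_i$. The following hold over any ring $B$.
\begin{enumerate}[(M1)]
\item Left multiplication by $\varphi_i(h)$ multiplies ${}^t(\Delta_i,\Delta_i')$ by $h$, and preserves $\Delta_j$ for $j\neq i$. Left multiplication by $U^-(B)$ preserves every $\Delta_j$.
\item If the $\Delta_i(g)$ are pairwise comaximal, then $g\in\varphi_1(h_1)\cdots\varphi_r(h_r)U^-(B)U^+(B)$, where $h_i$ has upper left entry $\Delta_i(g)$. One may take $h_i=1$ if $\Delta_i(g)=1$.
\end{enumerate}
Statement (M1) is read off from the weights. For (M2), first work over a field and let $g\in U^-wTU^+$. Then $\Delta_j(g)\neq0$ exactly when $w\omega_j=\omega_j$. So if $\Delta_i$ is the only minor that vanishes, then $w=s_i$ and $\Delta_i'(g)\neq0$. Under the hypothesis of (M2), the pair $(\Delta_1,\Delta_1')$ is therefore unimodular. Let $h_1$ have it as first column. Multiplication by $\varphi_1(h_1)^{-1}$ makes $\Delta_1=1$ and preserves the other $\Delta_j$. Continuing, we reach an element with all $\Delta_i=1$. It lies in the big cell and has trivial torus part.

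Call $g\in\G(R[t])$ \emph{monic} if all $\Delta_i(g)$ are monic polynomials. Put $y_i(p,q)=x_{\alpha_i}(p)x_{-\alpha_i}(q)$. It replaces $\Delta_i$ by $\Delta_i+p(\Delta_i'+q\Delta_i)$, which gives:
\begin{enumerate}[(M3)]
\item If $g$ is monic and $p,q$ are monic of large degree, then $y_i(p,q)g$ is monic.
\end{enumerate}

\begin{lemma}\label{reduce}
There is $M=M(\Phi)$ such that, for $R$ semilocal and $B=R[t]$, every monic $g\in\G(B)$ lies in $X^M\varphi_1(h_1)\cdots\varphi_r(h_r)X^M$ for some $h_i\in\SL_2(B)$ with monic upper left entries.
\end{lemma}

\begin{proof}
By the Bruhat decomposition there is a sequence $i_1,\dots,i_m$, depending only on $\Phi$, such that every element of $\G$ over any field has the form $y_{i_m}(p_m,q_m)\cdots y_{i_1}(p_1,q_1)$. A monic polynomial lies in only finitely many maximal ideals of $B$. At finitely many such ideals we may prescribe the residues of a monic polynomial of arbitrarily large degree: use the Chinese remainder theorem, then add a high power of a monic polynomial lying in all of them.

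Let $F$ be the finite set of maximal ideals containing some $\Delta_i(g)$. For $\mathfrak p\in F$, write $g^{-1}\bmod\mathfrak p$ in the form above, with parameters $p_j^{\mathfrak p},q_j^{\mathfrak p}$. Put $g_0=g$ and $g_j=y_{i_j}(p_j,q_j)g_{j-1}$. Here $p_j,q_j$ are monic of large degree, and are chosen to have
\begin{itemize}
\item residues $p_j^{\mathfrak p},q_j^{\mathfrak p}$ at each $\mathfrak p\in F$;
\item residue $0$ at each maximal ideal outside $F$ that contains some $\Delta_i(g_{j-1})$.
\end{itemize}
By (M3), each $g_j$ is monic. By induction, a maximal ideal $\mathfrak p\notin F$ contains at most one of the $\Delta_i(g_j)$. Indeed, either $g_j\equiv g_{j-1}$ modulo $\mathfrak p$, or $\mathfrak p$ contains no $\Delta_i(g_{j-1})$; and only one minor changes at each step. For $\mathfrak p\in F$ we have $g_m\equiv1$. So the $\Delta_i(g_m)$ are pairwise comaximal, and (M2) applies.
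\end{proof}

\begin{lemma}\label{short}
Let $\beta$ be a short simple root adjacent to a long simple root $\alpha$. There is $M=M(\Phi)$ such that $\varphi_\beta(\SL_2(B))\subseteq X^M\varphi_\alpha(\SL_2(B))X^M$ for every ring $B$.
\end{lemma}

\begin{proof}
Let $\beta=\alpha_i$ and $g=\varphi_\beta(h)$. Then $gv_i=av_i+cv_i'$ with $(a,c)$ unimodular. Since $\langle\omega_i-\beta,\alpha^\vee\rangle=1$, we have $x_{-\alpha}(p)v_i'=v_i'+pv''$, where $v''$ spans the extremal weight space of weight $\omega_i-\beta-\alpha$. Since $\alpha+\beta=s_\alpha\beta$, we have $x_{-\alpha-\beta}(q)v_i=v_i\pm qv''$. So the coefficients of $v_i,v_i',v''$ in $x_{-\alpha-\beta}(q)x_{-\alpha}(p)gv_i$ are $a$, $c$, $pc\pm qa$. Choose $p,q$ to make the last one equal to $1$. Left multiplication by $x_\alpha(1-c)$ now gives $\Delta_i'=1$, and then $x_\beta(1-a)$ gives $\Delta_i=1$. By (M1), every principal minor except the one for $\alpha$ equals $1$. Apply (M2).
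\end{proof}

\section{Key theorem: vanishing of quasimorphisms}\label{s:key}

If $\Phi\neq C_n$, the long roots form an irreducible simply laced system of rank at least $2$. So each long root lies in a closed subsystem of type $A_2$, and the corresponding $\varphi_\alpha$ factors through a homomorphism $\SL_3\to\G$.

\begin{proof}[Proof of Theorem~\ref{qm}]
We run the argument first for $\Phi=A_2$, and then for the other types. Every element of $\E(A)$ comes from $\E(R)$ for some polynomial ring $R=\ZZ[x_1,\dots,x_k]$. By (B), it suffices to show that each $\phi\in Q(\G(R))$ with $D(\phi)\leq1$ is bounded, hence zero.

\smallskip\noindent\emph{Step 1: a monic path.}
Let $g_1\in\G(R)$, and write it as a product of elements $y_i(a,b)$. Working from right to left, replace each factor by
\[
y_i\bigl(at+t^n(t-1),\ bt+t^n(t-1)\bigr),
\]
with $n$ large enough for (M3). We obtain a monic $g\in\E(R[t])$ with $g(0)=1$ and $g(1)=g_1$.

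\smallskip\noindent\emph{Step 2: the semilocal bound.}
Let $\mathcal S$ be the complement of a finite nonempty union of maximal ideals of $R$. The ring $R_{\mathcal S}$ is semilocal with finite residue fields. Put $B=R_{\mathcal S}[t]$.

We have $\G(B)=\E(B)$. Indeed, $\G=\E$ over semilocal rings, so it suffices to treat $h\in\G(B)$ with $h(0)=1$. For some $s\in\mathcal S$, the element $h(st)$ lies in $\G(R[t])=\E(R[t])$. Now substitute $t/s$ for $t$.

There is $C_0=C_0(\Phi)$ such that
\begin{equation}\label{local}
|\psi(g)|\leq C_0D(\psi)\qquad\text{for all }\psi\in Q(\G(B)).
\end{equation}
For $A_2$, this follows from Lemmas~\ref{root}, \ref{mennicke} and~\ref{reduce}. For the other types, apply the theorem for $A_2$ to $\SL_3(B)=\E_3(B)$. It shows that $\psi$ vanishes on $\varphi_\alpha(\SL_2(B))$ for $\alpha$ long. Roots of equal length are conjugate, so Lemma~\ref{short} bounds $\psi$ on $\varphi_\beta(\SL_2(B))$ for $\beta$ short. Lemma~\ref{reduce} again gives \eqref{local}.

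\smallskip\noindent\emph{Step 3: localization.}
For $a,c\in R$ and $h\in\G(B)$, put $\partial h=\partial_{a,c}h=h(a+c)h(a)^{-1}$. Let $C_1=4C_0+2$. We claim that there is $s\in\mathcal S$ with
\begin{equation}\label{dilate}
|\phi(\partial_{a,c}g)|\leq C_1\qquad\text{for all }(a,c)\in R\times sR.
\end{equation}
Suppose not. The sets $\{(a,c)\in R\times sR:|\phi(\partial_{a,c}g)|>C_1\}$, for $s\in\mathcal S$, are then nonempty and directed under reverse inclusion. Choose an ultrafilter $\mathcal U$ containing them.

The entries of $h(x+y)h(x)^{-1}-1$ lie in $yR_{\mathcal S}[x,y]$. Hence, for each $h\in\G(B)$ and $s'\in\mathcal S$, we have $\partial h\in\G(R,s'R)$ for $\mathcal U$-almost all $(a,c)$. Next,
\[
\partial(hh')=\partial h\cdot h(a)\,\partial h'\,h(a)^{-1}.
\]
Since $h\in\E(B)$, the element $h(a)$ is a product of $m$ root elements with parameters in $s^{-1}R$, where $m$ and $s\in\mathcal S$ do not depend on $a$. By Lemma~\ref{germ},
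\[
|\phi(\partial(hh'))-\phi(\partial h)-\phi(\partial h')|\leq1\qquad\text{for $\mathcal U$-almost all }(a,c).
\]
If $h$ is a root element, so is $\partial h$, and $\phi(\partial h)=0$. Thus $\Psi(h)=\lim_{\mathcal U}\phi(\partial h)$ is finite on $\G(B)=\E(B)$, and is a quasimorphism of defect at most $1$. Applying \eqref{local} to its homogenization gives $|\Psi(g)|\leq4C_0+1$. But $|\Psi(g)|\geq C_1$ by the choice of $\mathcal U$. This proves the claim.

\smallskip\noindent\emph{Step 4: patching.}
We choose $s_1,s_2,\dots$ satisfying \eqref{dilate}. Suppose that $I=(s_1,\dots,s_{j-1})$ is proper. Choose a maximal ideal above each minimal prime of $I$, let $\mathcal S$ be the complement of their union, and take $s_j\in\mathcal S$ from Step~3. Then $\dim R/(I,s_j)<\dim R/I$. Since $\dim R=k+1$, we reach the unit ideal after $n\leq k+2$ steps.

Write $1=c_1+\dots+c_n$ with $c_j\in s_jR$, and put $a_j=c_1+\dots+c_{j-1}$. Then
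\[
g_1=g(1)g(0)^{-1}=\partial_{a_n,c_n}g\cdots\partial_{a_1,c_1}g .
\]
Hence $|\phi(g_1)|\leq(k+2)(C_1+1)$, independently of $g_1$.
\end{proof}

\section{Measure equivalence and tight subgroups}\label{s:tight}

Let $\Phi,A,\Gamma,\Lambda$ be as in Theorem~\ref{main}, and put $E=\E(\Phi,A)$. Let $E_1\leq E$ be a finite index subgroup mapping onto $\Gamma$. Take an ergodic ME coupling $\Omega_0$ of $\Gamma$ and $\Lambda$, and induce it to the $(E\times\Lambda)$-space $\Omega=E\times_{E_1}\Omega_0$. We use three features of $\Omega$.
\begin{itemize}
\item There is a measurable $\Lambda$-equivariant map $\kappa\colon\Omega\to\Lambda$.
\item The group $E$ acts ergodically on $\Xi=\Omega/\Lambda\cong\kappa^{-1}(1)$, preserving a probability measure $\mu$.
\item The $E$-invariant maps on $\Omega$ are the maps on $Y=\Omega_0/\Gamma$, and $Y$ has a $\Lambda$-invariant probability measure.
\end{itemize}
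Null sets are ignored. A \emph{field over} $W\subseteq\Xi$ is a measurable $\Lambda$-equivariant map from the preimage of $W$ to a Borel $\Lambda$-space. By default, $W=\Xi$. A field is \emph{$H$-invariant} if it is constant on $H$-orbits.

Let $\Lambda$ act isometrically on a countable metric space $S$ with base point $o$. Put $f(\omega)=\kappa(\omega)o$ and $\ell_g(\omega)=d(f(\omega),f(g\omega))$. Then $\ell_g$ is a function on $\Xi$, and $\ell_{gh}\leq\ell_g\circ h+\ell_h$.

\begin{definition}
A subset $F\subseteq E$ is \emph{tight on} $W$ if $\sup_{g\in F}\mu\{x\in W:\ell_g(x)>M\}\to0$ as $M\to\infty$. It is \emph{tight} if it is tight on $\Xi$. For $H\leq E$, let $T(H)$ be the largest $H$-invariant subset of $\Xi$ on which $H$ is tight.
\end{definition}

The set $T(H)$ exists by exhaustion. Finite sets are tight, and so are inverses and finite products of tight sets. Subadditivity of $\ell$ gives $T(gHg^{-1})=gT(H)$, so $T(H)$ is invariant under the normalizer of $H$. It follows that, for subgroups $H,H'$ of a common abelian subgroup,
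\[
T(HH')=T(H)\cap T(H'),\qquad T(H')=T(H)\ \text{ if $H'\leq H$ has finite index.}
\]

Let $\mathcal B$ be the Borel space of nonempty bounded subsets of $S$. A nonzero finite measure on $\mathcal B$ has an equivariantly defined \emph{centre} in $\mathcal B$. Namely, take the least integer $M$ such that the subsets of some ball of radius $M$ carry more than half of the mass, and take the set of centres of all such balls.

Part (2) of the next lemma is a variant, without integrability, of Ozawa's theorem on length functions on groupoids \cite[Theorem~C]{Oza}.

\begin{lemma}\label{bounded}
\begin{enumerate}[$(1)$]
\item If there is an $H$-invariant $\mathcal B$-valued field over an $H$-invariant set $W$, then $W\subseteq T(H)$.
\item If $\inf_{g\in E}\mu\{\ell_g\leq M\}>1/2$ for some $M$, then $\Lambda$ has bounded orbits in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $C$ be the field, and put $\rho(\omega)=\sup_{p\in C(\omega)}d(f(\omega),p)$. This is a finite function on $W$, and $\ell_h\leq\rho+\rho\circ h$ there for $h\in H$.

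(2) Fix a probability measure $\nu$ on $E$ with full support, and put $Pv=\sum_g\nu(g)\,v\circ g$. For $p\in S$, let $v_p\in L^\infty(\Omega)$ be the weak$^*$ limit of $\frac1n\sum_{j=1}^nP^j\mathbf 1_{\{d(f,p)\leq M\}}$ along a fixed free ultrafilter. Then $Pv_p=v_p$ and $v_{\lambda p}(\lambda\omega)=v_p(\omega)$. Also $v_p+v_{p'}\leq1$ if $d(p,p')>2M$.

The function $V=\sup_pv_p$ lives on $\Xi$ and satisfies $V\leq PV$. Since $\mu$ is invariant and ergodic, $V$ is constant. We have $V>1/2$, because the integral of $v_o$ over $\kappa^{-1}(1)$ exceeds $1/2$. So $C(\omega)=\{p:v_p(\omega)>1/2\}$ is nonempty, of diameter at most $2M$.

In the identity $V-v_p(\omega)=\sum_g\nu(g)(V-v_p(g\omega))$, all terms are nonnegative. Hence $v_{p_j}(\omega)\to V$ implies $v_{p_j}(g\omega)\to V$ for every $g$. So $C(\omega)$ meets each $C(g\omega)$, and $\bigcup_gC(g\omega)$ is an $E$-invariant $\mathcal B$-valued field. It pushes the measure of $Y$ to a $\Lambda$-invariant probability measure on $\mathcal B$. The centre of that measure is a $\Lambda$-invariant bounded set.
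\end{proof}

Call two long roots \emph{neighbours} if they form an angle of $60^\circ$ when $\Phi\neq C_n$, or of $90^\circ$ when $\Phi=C_n$. The resulting graph on long roots is connected, and neighbouring root subgroups commute. Moreover, every root subgroup commutes with some long root subgroup, namely that of the highest root of a suitable positive system.

\begin{lemma}\label{dich}
Either all long root subgroups are tight, or $T(X_\alpha)$ is null for every long root $\alpha$.
\end{lemma}

\begin{proof}
We show that $T(X_\alpha)\subseteq T(X_\gamma)$ for neighbours $\alpha,\gamma$. The sets $T(X_\alpha)$ then all coincide, so they are $E$-invariant, and ergodicity finishes the proof.

We have $\gamma=\alpha+m\beta$ for a root $\beta$, where $m=2$ in type $C_n$ and $m=1$ otherwise. The group $X_\beta$ commutes with $X_\gamma$. It normalizes the abelian group $\prod_{j=0}^mX_{\alpha+j\beta}\cong A^{m+1}$. With suitable signs in this isomorphism,
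\[
L_a:=x_\beta(a)X_\alpha x_\beta(-a)=A\cdot(1,a,\dots,a^m).
\]
Hence $L_{a_0}\cdots L_{a_m}$ contains $x_\gamma(vA)$, where $v=\prod_{i<j}(a_j-a_i)$ is the Vandermonde determinant.

For $x\in\Xi$, put $I(x)=\{a\in A:x\in T(x_\gamma(aA))\}$. This is an ideal, and $x\mapsto I(x)$ is $X_\beta$-invariant. Since $A$ is countable and noetherian, it has countably many ideals, and $x\in T(x_\gamma(I(x)))$. So $x\in T(X_\gamma)$ whenever $I(x)$ has finite index.

Let $I$ be an ideal of infinite index, and put $W=\{x\in T(X_\alpha):I(x)=I\}$. Some prime $\mathfrak p\supseteq I$ has infinite index. Choose $a_0,a_1,\dots$ distinct modulo $\mathfrak p$. The sets $x_\beta(a_j)W\subseteq T(L_{a_j})$ have equal measure. No point lies in $m+1$ of them, since a Vandermonde determinant of the $a_j$ would then lie in $I\subseteq\mathfrak p$. So $W$ is null.
\end{proof}

\begin{lemma}\label{Z}
If the long root subgroups are tight, then so is $Z=\bigcup_{h\in E}hXh^{-1}$.
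\end{lemma}

\begin{proof}
By Lemma~\ref{univ}(1) and conjugacy, it suffices to find one tight short root subgroup, when short roots exist. Take $\alpha,\beta$ as in Lemma~\ref{short}. For fixed $a\in A$, the group $x_\beta(a)X_\alpha x_\beta(-a)$ is tight. Remove the long root factors from the commutator formula. Outside type $G_2$, the choice $a=1$ shows that $X_{\alpha+\beta}$ is tight.

In type $G_2$, we find that $\{x_{\alpha+\beta}(\pm ab)x_{\alpha+2\beta}(\pm a^2b):b\in A\}$ is tight for each $a$. Comparing the parameters $(a,b)$ and $(1,ab)$ shows that $x_{\alpha+2\beta}((a^2-a)A)$ is tight. The elements $a^2-a$ generate a finitely generated ideal. The quotient by it is a finitely generated Boolean ring, hence finite. So $X_{\alpha+2\beta}$ is tight.
\end{proof}

\section{Property $\TT$}

\begin{proposition}\label{TT}
If $\Phi\neq C_n$, then $\Lambda$ has property $\TT$.
\end{proposition}

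\begin{proof}
Let $q$ be a quasi-cocycle into $(\sigma,\mathcal H)$, of defect at most $D>0$. We may assume that $\mathcal H$ is separable, and we view it as a real Hilbert space. Apply Section~\ref{s:tight} to $S=\Lambda$ with the metric
\[
d(\lambda,\lambda')=\|q(\lambda^{-1}\lambda')\|+\|q(\lambda'^{-1}\lambda)\|+2D\qquad(\lambda\neq\lambda').
\]
The group $E$ acts on fields by $(gv)(\omega)=v(g^{-1}\omega)$. Write $|v|$ for the pointwise norm. Define $\mathcal H$-valued fields by
\[
b(g)(\omega)=\sigma(\kappa(\omega))\,q\bigl(\kappa(\omega)^{-1}\kappa(g^{-1}\omega)\bigr).
\]
Then $|b(gh)-b(g)-gb(h)|\leq D$, and $|b(g)|-D\leq\ell_{g^{-1}}\leq2|b(g)|+4D$.

Let $e\colon\mathcal H\to\mathcal F$ be the Gaussian embedding: $\langle e(v),e(w)\rangle=\exp(-\|v-w\|^2)$, and the vectors $e(v)$ span a dense subspace. Each affine isometry of $\mathcal H$ induces a unitary of $\mathcal F$. In particular, $\Lambda$ acts on $\mathcal F$ through $\sigma$, and translation by $v$ induces a unitary $U_v$. Let $\mathcal K$ be the Hilbert space of $\mathcal F$-valued fields that are square integrable over $\Xi$.

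\smallskip\noindent\emph{Step 1: $Z$ is tight.}
Since $E$ is countable, we can choose $0<\epsilon_n\leq2^{-n}$ so small that
\[
\tilde b(g)=\bigoplus_n\bigl(e(\epsilon_nb(g))-e(0)\bigr)
\]
lies in $\bigoplus_n\mathcal K$ for every $g$. Let $\pi(g)$ act on the $n$-th summand by $u\mapsto U_{\epsilon_nb(g)}(gu)$. Then
\[
\tilde b(g)+\pi(g)\tilde b(h)=\bigoplus_n\bigl(e(\epsilon_n(b(g)+gb(h)))-e(0)\bigr).
\]
This is within $(2D^2\sum\epsilon_n^2)^{1/2}$ of $\tilde b(gh)$. Each long root subgroup lies in the image of $A^2$ under a homomorphism $\E_2(A)\ltimes A^2\to\E_3(A)\to E$. By (D), $\tilde b$ is bounded on it. Now $\|\tilde b(g)\|^2=2\int\Theta(|b(g)|)\,d\mu$, where $\Theta(t)=\sum_n(1-\exp(-\epsilon_n^2t^2))$ increases to infinity. So the long root subgroups are tight, and Lemma~\ref{Z} applies.

\smallskip\noindent\emph{Step 2: $b$ is close to a quasimorphism.}
Let $z$ run through a finite set of root elements generating $E$. From $zh=h(h^{-1}zh)$ we get
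\[
|zb(h)-b(h)|\leq|b(z)|+|hb(h^{-1}zh)|+2D.
\]
By Step~1, the right side is bounded in probability, uniformly in $h\in E$. So the unit vectors $e(\epsilon b(h))\in\mathcal K$ become almost invariant as $\epsilon\to0$, uniformly in $h$. By (C), we may fix $\epsilon>0$ such that each of them is within $1/20$ of an $E$-invariant vector $u_h\in\mathcal K$. Put
\[
C_h(\omega)=\{v\in\mathcal H:\|e(\epsilon v)-u_h(\omega)\|<1/4\}.
\]
These open sets are $E$-invariant and $\Lambda$-equivariant, and have diameter at most $1/\epsilon$. With probability at least $9/10$ they contain $b(h)(\omega)$. By ergodicity they are almost surely nonempty. Their circumcentres form an $E$-invariant field $\bar b(h)$, with
\begin{equation}\label{near}
\mu\{|b(h)-\bar b(h)|\leq1/\epsilon\}\geq9/10.
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
Pointwise inner products of $E$-invariant fields are constant, so these fields form a Hilbert space $\mathcal H_0$. The constant function $|\bar b(gh)-\bar b(g)-\bar b(h)|$ is at most $D'=D+3/\epsilon$ on a set of measure at least $7/10$, hence everywhere. For a unit vector $v\in\mathcal H_0$, the function $\langle\bar b(\cdot),v\rangle$ is thus a quasimorphism on $E$ of defect at most $D'$. By Theorem~\ref{qm} its homogenization is zero, so it is bounded by $D'$. Hence $|\bar b(h)|\leq D'$ for all $h$. By \eqref{near} and Lemma~\ref{bounded}(2), $q$ is bounded.
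\end{proof}

\section{Actions on hyperbolic spaces, and the proof of the main theorem}\label{s:hyp}

Let $\Lambda$ act isometrically on a hyperbolic geodesic space. We apply Section~\ref{s:tight} to an orbit $S=\Lambda o$. Its boundary $\partial S$ is a Polish space. Fix $\delta$ such that $(u|w)_o\geq\min\{(u|v)_o,(v|w)_o\}-\delta$ on $S\cup\partial S$.

The next lemma is Adams' argument \cite{Ada}. Horofunctions are used as in \cite{MT} to avoid assuming properness.

\begin{lemma}\label{adams}
Let $H\leq E$ be abelian, with $T(H)$ null. There is an $H$-invariant field $\xi_H$ of nonempty subsets of $\partial S$ with at most two points, which contains every other such field. It is invariant under the normalizer of $H$.
\end{lemma}

\begin{proof}
Let $\bar S$ be the closure in $\RR^{S\times S}$ of the functions $(u,v)\mapsto d(u,p)-d(v,p)$, for $p\in S$. It is a compact metrizable $\Lambda$-space. For $h\in\bar S$, put $(u|h)_o=\frac12(d(o,u)-h(u,o))$. Then $(u|v)_o\geq\min\{(u|h)_o,(v|h)_o\}-\delta$.

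If $(\cdot|h)_o$ is unbounded, all sequences along which it tends to infinity converge to a single point of $\partial S$. Otherwise $h(u,o)\geq d(o,u)-\mathrm{const}$, and the points where $h(\cdot,o)$ is within $1$ of its infimum form an element of $\mathcal B$. This defines an equivariant Borel map $\bar S\to\partial S\sqcup\mathcal B$.

Likewise, three distinct points $\xi_i\in\partial S$ give an element of $\mathcal B$, namely the set where $u\mapsto\sum_{i<j}(\xi_i|\xi_j)_u$ is within $1$ of its infimum.

By the Markov--Kakutani theorem, there is an $H$-invariant field of probability measures on $\bar S$. Push it to $\partial S\sqcup\mathcal B$. It gives no mass to $\mathcal B$, and its third power gives no mass to distinct triples in $\partial S$. Otherwise, taking centres would contradict Lemma~\ref{bounded}(1). So it is carried by at most two points of $\partial S$.

For the same reason, a countable union of $H$-invariant fields of one or two points still has at most two points. Let $\xi_H$ maximize the integral of the cardinality. It contains all the others, so it is canonical.
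\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}$(i)$]
Suppose that $a,a'\in\Lambda$ are independent loxodromic elements. We consider the two cases of Lemma~\ref{dich}.

\smallskip\noindent\emph{Case 1: $T(X_\alpha)$ is null for all long $\alpha$.}
If $\alpha,\gamma$ are neighbours, then $\xi_{X_\alpha}$ is $X_\gamma$-invariant, so $\xi_{X_\alpha}\subseteq\xi_{X_\gamma}$. Hence all these fields coincide, and they are $E$-invariant. Integrating over $Y$ gives a $\Lambda$-invariant probability measure on $\partial S$. By north--south dynamics, it is carried by the fixed points of $a$ and also by those of $a'$. This is impossible.

\smallskip\noindent\emph{Case 2: the long root subgroups are tight.}
Then $Z$ is tight by Lemma~\ref{Z}. The $\Lambda$-orbits are unbounded, so Lemma~\ref{bounded}(2) gives $h_n\in E$ with $\mu\{\ell_{h_n}>n\}\geq1/3$. For $K\subseteq S$, take weak$^*$ limits in $L^\infty(\Omega)$ along a fixed free ultrafilter and put
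\[
\theta(K)=\inf_{M\in\mathbb N}\ \lim_n\ \mathbf 1_{K\setminus B(o,M)}\circ f\circ h_n .
\]
Then $\theta$ is finitely additive, $\theta(\lambda K)(\lambda\omega)=\theta(K)(\omega)$, and $\theta(S)\neq0$.

Let $K_r(a)$ be the set of $p\in S$ with $(p|a^+)_o\leq r$ and $(p|a^-)_o\leq r$, where $a^\pm$ are the fixed points of $a$. By independence, $S=K_r(a)\cup K_r(a')$ for large $r$. So it suffices to show that $\theta(K_r(a))=0$ for every loxodromic $a$ and every $r$.

Put $K=K_r(a)$ and $K'=K_{r+\delta}(a)$. If $p\in K$, $d(p,p')\leq M$ and $d(o,p)>M+r+\delta$, then $(p|p')_o>r+\delta$, and so $p'\in K'$. Now fix $g\in E$. All its conjugates lie in one power of $Z$. Hence the functions
\[
d(f(h_n\omega),f(h_ng\omega))=\ell_{h_ngh_n^{-1}}(h_n\omega)
\]
are bounded in probability, uniformly in $n$, on $\Xi$ and thus on every subset of $\Omega$ of finite measure. Integrating over such subsets, we obtain $\theta(K)\leq\theta(K')\circ g$. Therefore
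\[
\theta(K)\leq\underline\theta(K'):=\inf_{g\in E}\theta(K')\circ g,
\]
and $\underline\theta(K')$ is a function on $Y$.

By north--south dynamics, $a^nK'\cap K'=\emptyset$ for all large $n$. So $K'$ has infinitely many pairwise disjoint translates $\lambda_jK'$. The functions $\underline\theta(\lambda_jK')$ have sum at most $1$, and they have the same integral over $Y$. Hence $\underline\theta(K')=0$, and $\theta(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}$(ii)$ and $(iii)$]
Finite index subgroups of $\Lambda$ are again measure equivalent to $\Gamma$. So $(i)$, property (T) and Proposition~\ref{TT} apply to them.

Suppose that an action has a loxodromic element. By $(i)$ and Gromov's classification, a subgroup of index at most $2$ fixes a boundary point. Its Busemann quasimorphism is nonzero on loxodromic elements; see \cite[Section~3]{CCMT}. For $\Phi\neq C_n$, this contradicts Proposition~\ref{TT}. This proves $(ii)$.

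We deduce $(iii)$ as in \cite{Mim18} and \cite{BW}. Let $H$ be the image of $\Lambda$. If $H$ acts acylindrically with unbounded orbits, then it is infinite virtually cyclic or has independent loxodromic elements \cite[Theorem~1.1]{Osi}. Property (T) and $(i)$ exclude both.

A subgroup of $\mathrm{MCG}(\Sigma_g)$ is virtually abelian, or virtually maps onto an acylindrically hyperbolic group \cite[Theorem~8.10]{DGO}. So in this case $H$ is virtually abelian, and finite by (T).

For $H\leq\mathrm{Out}(F_N)$, use induction on $N$. A subgroup containing a fully irreducible element is infinite virtually cyclic or acylindrically hyperbolic \cite{BF,Osi}, so $H$ contains no such element. By \cite{HM}, $H$ virtually preserves the conjugacy class of a nontrivial proper free factor $F$. By induction, its images in $\mathrm{Out}(F)$ and $\mathrm{Out}(F_N/\langle\!\langle F\rangle\!\rangle)$ are finite. So $H$ virtually acts on $H_1(F_N,\ZZ)$ through an abelian group, and by (T) it virtually acts trivially. Every nontrivial subgroup of the kernel of $\mathrm{Out}(F_N)\to\mathrm{GL}_N(\ZZ)$ maps onto $\ZZ$ \cite[Corollary~2.9]{BW}. By (T) again, $H$ is finite.
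\end{proof}

\section{Final remarks on the hypotheses}\label{s:final}

For $\Lambda=\Gamma$, the statements on loxodromic elements in Theorem~\ref{main} hold for every commutative ring, since any two elements are defined over a finitely generated subring. The other two hypotheses are addressed by Theorem~\ref{sharp}, which we now prove.

\begin{proof}[Proof of Theorem~\ref{sharp}$(1)$]
The real algebraic set $\mathrm{Hom}(A,\RR)$ is infinite and has finitely many path components. So it contains a path $(\rho_s)_{s\in[0,1]}$ with $\rho_0\neq\rho_1$.

The universal cover of $\mathrm{Sp}_{2n}(\RR)$ carries a homogeneous quasimorphism $\mathrm{rot}$. On the cover of a long root $\SL_2(\RR)$, it is the translation number for the action on the circle of rays, up to normalization \cite{BG}. For $g\in\E(C_n,A)$, lift the path $\rho_s(g)$ to $\tilde g_s$, and put $\phi(g)=\mathrm{rot}(\tilde g_1)-\mathrm{rot}(\tilde g_0)$. This does not depend on the lift, and $\phi\in Q(\E(C_n,A))$.

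Choose $p\in A$ with $\rho_0(p)<0<\rho_1(p)$; an element $ma+m'$ with $m,m'\in\ZZ$ and $\rho_0(a)\neq\rho_1(a)$ will do. Let $g=x_\alpha(1)x_{-\alpha}(-p)$ with $\alpha$ long. The corresponding element of $\SL_2$ has trace $2-p$. It fixes a ray at $s=0$ and fixes none at $s=1$. So the translation number is an integer at $s=0$ but not at $s=1$, and $\phi(g)\neq0$. By \cite[Lemma~4.15]{ABO}, $g$ is loxodromic for an action on a quasi-line.
\end{proof}

For part (2) we use a noncommutative analogue of the building in \cite{Sou}. The argument is inspired by the treatment of Kac--Moody--Steinberg groups in \cite{CCKW}. Let $R=\mathbb F_2\langle x,y\rangle$. We need two results.
\begin{itemize}
\item The ring $R$ is a domain, and finitely generated projective $R$-modules are free of well defined rank \cite{Coh}.
\item Free algebras over fields are universal for $GE_n$ \cite{Sil}. Since $R^\times=\{1\}$, this says that $\E_3(R)$ is presented by the elementary matrices $e_{ij}(r)$ and the Steinberg relations.
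\end{itemize}

\begin{proof}[Proof of Theorem~\ref{sharp}$(2)$]
View $R^3$ as a right module of columns. Let $\mathcal I$ be the bipartite incidence graph of its direct summands of ranks $1$ and $2$. Suppose that distinct rank $2$ summands $P,P'$ contain a rank $1$ summand $L$. The map $R\cong P/L\to R^3/P'\cong R$ is nonzero, hence injective, so $P\cap P'=L$. Thus $\mathcal I$ has girth at least $6$.

\smallskip\noindent\emph{The complex.}
For $\lambda\in\ZZ^3$, filter $R^3$ by $F^\lambda_n=\{v:\deg v_i\leq n+\lambda_i\text{ for all }i\}$. Up to a shift of $n$, these filtrations are the vertices $\ZZ^3/\ZZ(1,1,1)$ of the plane $\mathcal A$ tiled by equilateral triangles. Let $K$ be the simplicial complex formed by all translates of $\mathcal A$ under $\E_3(R)$; its vertices are filtrations up to shift. The matrix $e_{ij}(r)$ fixes the half-plane $\lambda_i-\lambda_j\geq\deg r$, so $K$ is connected. An element fixing a vertex $F$ cannot shift it, by counting dimensions, and so it permutes each finite set $F_n$. Hence stabilizers are finite.

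A neighbour of $F$ has a unique representative $F'$ with $F_{n-1}\subseteq F_n'\subseteq F_n$ for all $n$. It is determined by the submodule $\bigoplus F_n'/F_{n-1}$ of $\operatorname{gr}F\cong R^3$. Computing in a translate of $\mathcal A$, we see that this submodule is a summand of rank $1$ or $2$, and that triangles give inclusions of summands. So the link of $F$ embeds in $\mathcal I$.

If $F=gF^\lambda$, these summands are spanned by homogeneous elements of degrees among the $-\lambda_i$. Those degrees are determined by the numbers $\dim F_n$, so links are finite. By the link condition \cite[Chapter~II.5]{BH}, the universal cover $\tilde K$ is a proper CAT(0) space.

Lift $\mathcal A$ to $\tilde K$, and lift each $e_{ij}(r)$ so that it fixes the lift of its half-plane. The half-planes involved in any one Steinberg relation have a common point, so the lifts satisfy that relation. Hence $\E_3(R)$ acts on $\tilde K$, and the action is proper.

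\smallskip\noindent\emph{A rank one element.}
Let $v=(1,0,-1)$ and $w=-v$ in $\mathcal A$. The matrix
\[
a=e_{23}(x)e_{12}(x)e_{13}(y^2)=\begin{pmatrix}1&x&y^2\\0&1&x\\0&0&1\end{pmatrix}
\]
fixes $v$, as each factor does, and acts on $\operatorname{gr}F^v\cong R^3$ by the same matrix. In the link of $v$, the direction of $w$ is the midpoint of the edge joining $L=e_3R$ and $P=e_2R+e_3R$.

Since $xR\cap y^2R=0$, we have $P\cap aP=0$. Since $Rx\cap Ry^2=0$, no nonzero row annihilates both $L$ and $aL$, so no rank $2$ summand contains both. Each of $L,P$ is therefore at least three edges away from each of $aL,aP$. So the directions of $w$ and $aw$ are at distance at least $4\pi/3$ in the link of $v$. By symmetry, $b=e_{21}(x)e_{32}(x)e_{31}(y^2)$ fixes $w$, and the directions of $v$ and $bv$ are at distance at least $4\pi/3$ in the link of $w$.

The translates of $[w,v]\cup[v,aw]$ under $\langle ab\rangle$ thus form a local geodesic in $\tilde K$, which is an axis of $ab$. It bounds no flat half-plane, since such a half-plane would join its two directions at $v$ by a path of length $\pi$ in the link. So $ab$ has rank one. A group that acts properly on a proper CAT(0) space with a rank one element is virtually cyclic or acylindrically hyperbolic \cite{Sis,Osi}, and $\E_3(R)$ is not virtually cyclic.
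\end{proof}

\end{document}
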